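# Complete toric Spin(7)- and G₂-manifolds from tropical curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Madsen and Swann showed that the singular orbits of a toric Spin(7)-manifold project to a balanced trivalent graph in ℝ⁴. We prove a converse. Every finite smooth tropical curve in ℝ⁴ comes from a complete toric Spin(7)-manifold: exactly if the curve has no cycles, and after an arbitrarily small displacement of its vertices in general. Some infinite curves are also realised. This gives complete toric manifolds with holonomy Spin(7), and with holonomy G₂, with quartic volume growth and any second Betti number, including infinity.

## 1. Introduction

Moroianu and Nagy [MN] describe toric nearly Kähler manifolds by using the multi-moment map as coordinates on the orbit space. The geometry is encoded in the Gram matrix of the Killing fields, and the manifold is rebuilt from this matrix by integrating closed curvature forms. We use an inverse construction of this kind to solve a global existence problem in exceptional holonomy.

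A *Cayley form* is a 4-form defining a Spin(7)-structure. It is torsion-free if and only if it is closed. Let $\Lambda$ be a lattice in Euclidean $\mathbb R^4$ and let $T=\mathbb R^4/2\pi\Lambda$. Given a $T$-action, $U_v$ is the vector field generated by $v\in\mathbb R^4$, and $U_i=U_{e_i}$.

A *toric Spin(7)-manifold* has a closed Cayley form $\Phi$, an effective $T$-action preserving it, and an invariant map $\nu:M\to\mathbb R^4$ with
$$d\nu_i=\Phi(U_j,U_k,U_l,\cdot)\qquad (ijkl\text{ an even permutation}).$$
Toric G₂-manifolds are defined similarly, with a 3-torus [MS1].

A *smooth tropical curve* is a nonempty union $\Gamma\subset\mathbb R^4$ of edges (closed segments, rays or lines) such that:

- each edge $e$ is parallel to a primitive vector $v_e\in\Lambda$;
- edges meet only in common endpoints;
- each endpoint, or *vertex*, lies on exactly three edges, whose outgoing primitive vectors sum to zero, and two of these vectors extend to a basis of $\Lambda$.

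Let $\Lambda_\Gamma$ be the subgroup generated by the $v_e$. Call $\Gamma$ *sparse* if it has finitely many vertices, finitely many edge directions, and
$$\sum_{e\cap f=\emptyset}\operatorname{dist}(e,f)^{-1/8}<\infty .$$
Every curve with finitely many edges is sparse.

### Previous results

Madsen and Swann [MS2, §4] proved that $\nu$ induces a local homeomorphism $M/T\to\mathbb R^4$, and that the singular orbits locally map to a smooth tropical curve. They knew no complete example with holonomy Spin(7).

Cavalleri [C] constructed the first two such examples, with volume growth $r^6$. He obtains infinitely many only conditionally, assuming that certain Calabi–Yau existence theorems extend to orbifolds. The growth rates he records for all known complete noncompact holonomy Spin(7) metrics are $r$, $r^6$, $r^7$ and $r^8$.

For G₂, Foscolo, Haskins and Nordström [FHN] give many complete examples on circle bundles over asymptotically conical Calabi–Yau threefolds. In the toric case, the graphs are lifts of the graphs of the threefolds [DMS]. Li [L] constructed Calabi–Yau metrics on $\mathbb C^3$ with quartic growth, corresponding to a curve with one vertex.

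Hyperkähler manifolds of infinite topological type go back to [AKL]. I know of no earlier example with holonomy G₂ or Spin(7), and of no general existence theorem for a prescribed graph.

### New results

**Theorem.** *Let $\Gamma$ be a sparse smooth tropical curve and let $\delta>0$. There is a complete toric Spin(7)-manifold $(M,\Phi)$ with the following properties.*

(a) *The map $\nu$ induces a homeomorphism $M/T\to\mathbb R^4$. The singular orbits map to a curve $\Gamma'$ obtained from $\Gamma$ by moving the vertices less than $\delta$, keeping all edge directions and the lines that contain the unbounded edges. If $\Gamma$ has no cycles, then $\Gamma'=\Gamma$.*

(b) *The curvature is bounded, and balls of large radius $r$ have volume comparable to $r^4$.*

(c) *$\pi_1(M)=\Lambda/\Lambda_\Gamma$, and $\pi_2(M)$ has rank $\#\text{edges}-\#\text{vertices}-\operatorname{rank}\Lambda_\Gamma$.*

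(d) *If $\Lambda_\Gamma=\Lambda$, the holonomy is Spin(7).*

(e) *If $\Lambda=\Lambda_\Gamma\oplus\mathbb Zu$ with $0\ne u\perp\Lambda_\Gamma$, then $M=S^1\times M'$ isometrically, where $M'$ is a simply connected toric manifold with holonomy G₂.*

**Corollary.** *For each $b\in\{0,1,2,\dots,\infty\}$ there are complete simply connected toric manifolds with holonomy Spin(7), and with holonomy G₂, that have $b_2=b$ and quartic volume growth.*

*Proof.* Take $\Lambda=\mathbb Z^4$ and $k=4$ or $3$. Use $b+k$ lines $2^n(1,1,1,1)+\mathbb Re_{i(n)}$, $n=1,2,\dots$, where $i(n)$ runs cyclically through $1,\dots,k$. The $n$th and $m$th lines are at least $|2^n-2^m|$ apart, so the curve is sparse. Apply the Theorem and the Hurewicz theorem. ∎

The proof starts from an explicit closed 4-form built from the Newtonian potential of $\Gamma$. Li used this potential for a single vertex, and we insert his metric at the vertices. The resulting form is nearly a Cayley form, but its error need not be square integrable. One correction on flat $\mathbb R^4$ makes the error small in $L^2$, and a version of Joyce's perturbation argument removes it. The Corollary uses no vertices, so it does not depend on Li's theorem.

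## 2. A closed four-form

Let $\theta=(\theta_1,\dots,\theta_4)$ be a connection on a $T$-bundle over an open subset of $\mathbb R^4$. Let $*$ be the Hodge star of $\mathbb R^4$, and define $*\theta_i$ by the same formula as $*dx_i$. Repeated indices are summed. For a symmetric matrix $S$, put
$$\varpi_S=S_{ij}\,dx_i\wedge\theta_j,\qquad A_S=S_{ij}\,\theta_i\wedge *dx_j,\qquad \varpi=\varpi_I .$$
For $V>0$, the Madsen–Swann form [MS2, Prop. 3.2]
$$\Phi_V=\det V\,\big(\tfrac12\varpi_{V^{-1}}^2+A_I\big)-dx_i\wedge*\theta_i$$
is a Cayley form with metric $\theta^tV^{-1}\theta+\det V\,dx^tV^{-1}dx$. It is polynomial in $V$. Its derivative at $I$ in the direction $H$ is
$$L_H=t\big(\tfrac12\varpi^2+A_I\big)-\varpi\wedge\varpi_H,\qquad t=\operatorname{tr}H.$$
Define
$$\Psi_H=\Phi_I+L_H+A_{N(H)},\qquad N(H)=\tfrac12(t^2-\operatorname{tr}H^2)I-tH+H^2,$$
$$F_i(H)=*(dH_{ij}\wedge dx_j).$$
These definitions are SO(4)-equivariant.

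Suppose $H=hP$ with $P=e_1e_1^t$. For $(jkl)$ a cyclic permutation of $(234)$, put $\omega_j=\theta_1\wedge dx_j+(1+h)\,dx_k\wedge dx_l$. Then $N(H)=0$, and expansion gives
$$\Psi_{hP}=\Phi_{I+hP}=\tfrac12\omega_2^2-dx_1\wedge\theta_2\wedge\theta_3\wedge\theta_4+\sum_{(jkl)}\omega_j\wedge(dx_1\wedge\theta_j-\theta_k\wedge\theta_l).\tag{1}$$
If $\partial_1h=0$ and $d\theta=F(hP)$, then $d\omega_j=0$. This is the Gibbons–Hawking ansatz.

**Lemma 1.** *If $\partial_iH_{ij}=0$ and $d\theta=F(H)$, then $d\Psi_H=0$.*

*Proof.* The form $d\Psi_H$ is a sum of a term linear in $\partial H$ and a term bilinear in $(H,\partial H)$.

The admissible tensors $\partial_kH_{ij}$ form the trace-free part of $S^2\mathbb R^4\otimes(\mathbb R^4)^*$. This is an irreducible GL(4)-module, so it is spanned by the tensors $n_in_j\xi_k$ with $\xi(n)=0$. The linear term vanishes on these by (1), and hence vanishes identically.

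Let $D$ be the antiderivation that kills functions and the $dx_i$ and sends $\theta_i$ to $F_i$. Then $DA_S=0$ for degree reasons, and
$$D\varpi_S\wedge\varpi_{S'}=-S_{ki}S'_{lm}(\partial_kH_{il}-\partial_lH_{ik})\,\mathrm{vol}\wedge\theta_m .$$
Therefore $DL_H=f_m\,\mathrm{vol}\wedge\theta_m$, where
$$f_m=t\,\partial_mt-H_{lm}\partial_lt+H_{ki}\partial_kH_{im}-H_{ki}\partial_mH_{ki}=\partial_lN(H)_{lm}.$$
The bilinear term is $DL_H+dA_{N(H)}$, and $dA_{N(H)}=-\partial_lN(H)_{lm}\,\mathrm{vol}\wedge\theta_m$. ∎

### The edge model

Let $v\in\Lambda$ be primitive, and rotate so that $v=|v|e_1$. Take $h=|v|/(2|(x_2,x_3,x_4)|)$ and a connection $\theta^0$ with curvature $F(hP)$. The bundle extends over the $x_1$-axis to
$$X_v=\mathbb R\times(\text{Taub–NUT}\times_{S^1}T),$$
where $S^1\subset T$ is generated by $v$. The functions $x_i$, the forms $\theta^0_j,\omega_j$ for $j\ge2$, and the Cayley form (1) are smooth on $X_v$.

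**Lemma 2.** *Let $S$ be a smooth symmetric matrix function and $\gamma$ a smooth $\mathbb R^4$-valued 1-form on an open subset of $\mathbb R^4$. Then $\Psi_{hP+S}$, formed with $\theta=\theta^0+\gamma$, is a polynomial in the components of $S$ and $\gamma$ whose coefficients are fixed smooth forms on $X_v$.*

*Proof.* Replacing $\theta^0$ by $\theta$ amounts to acting by the smooth endomorphism $I+\gamma_i\otimes U_i$. So we may assume $\gamma=0$.

Let $S^\perp$ be the lower $3\times3$ block of $S$, and let $S'=(\operatorname{tr}S^\perp)I_3-S^\perp$, extended by zero. Then
$$\Psi_{hP+S}-\Psi_{hP}=L_S+A_{N(S)}+hA_{S'}.$$
For distinct $j,k\ge2$, the form $\theta_1\wedge dx_j\wedge dx_k=\omega_j\wedge dx_k$ is smooth. Hence all the forms $\theta_i\wedge*dx_j$ are smooth. Modulo terms with smooth coefficients,
$$L_S\equiv S'_{jk}\,dx_1\wedge\theta_1\wedge dx_j\wedge\theta_k,\qquad L_S+hA_{S'}\equiv S'_{jk}\,dx_1\wedge\omega_j\wedge\theta_k .$$
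The last expression also has smooth coefficients. ∎

### The potential of a curve

Let $P_e$ be the orthogonal projection onto $\mathbb Rv_e$. For a sparse curve, define
$$h_e(x)=\frac{|v_e|}{2\pi}\int_e\frac{ds(y)}{|x-y|^2},\qquad H=\sum_eh_eP_e .\tag{2}$$
We have $|\partial^kh_e|\le C_k\operatorname{dist}(x,e)^{-1-k}$. So the sum converges and is harmonic off the curve.

The divergence of $h_eP_e$ is the sum, over the endpoints $p$ of $e$, of the outgoing primitive vector times $(2\pi|x-p|^2)^{-1}$. Balancing therefore gives $\partial_iH_{ij}=0$. The 1-forms $H_{ij}dx_j$ are thus harmonic and coclosed, so $F(H)$ is closed.

Near an interior point of $e$, the matrix $H$ differs from that of the edge model by a smooth matrix. Hence $F(H)$ has period $\pm2\pi v_e$ on a sphere linking $e$. The complement of the curve is simply connected, and these spheres generate its second homology. So $F(H)$ is the curvature of a $T$-bundle with connection, unique up to isomorphism.

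### The vertex model

Apply this to the three rays that prolong the edges at a vertex $p$. We obtain $H^p$, $\theta^p$ and $\Psi^p=\Psi_{H^p}$. Rotate so that the rays are parallel to the $(x_1,x_2)$-plane, and write $\theta$ for $\theta^p$ in this subsection.

The bundle reduces to the 2-torus $T'$ generated by the edge directions, and $d\theta_3=d\theta_4=0$. With $V=I+H^p$, define on the $T'$-bundle
$$\omega^{(1)}=\theta_1\wedge dx_2-\theta_2\wedge dx_1+(1+\operatorname{tr}H^p)\,dx_3\wedge dx_4,$$
$$\Omega=-\zeta_1\wedge\zeta_2\wedge(dx_3+i\,dx_4),\qquad \zeta_j=V_{2j}dx_1-V_{1j}dx_2+i\theta_j .$$
This is Li's first-order ansatz, written in an orthonormal basis with $\mu_1=-x_2$, $\mu_2=x_1$ and $\eta=x_3+ix_4$. Put $r_p=|x-p|$, and let $\ell$ be one plus the distance to the curve.

**Li's theorem** ([L, Chapter 2], the existence theorem with its metric deviation estimate). *Complete the $T'$-bundle by the Taub–NUT model over the open rays and by a point over $p$. The result is equivariantly $\mathbb C^3$, with holomorphic volume form $\Omega$. It has a complete invariant Kähler metric $\omega$ with $\omega^3=\frac34 i\,\Omega\wedge\bar\Omega$. Outside a compact set, $\omega=\omega^{(1)}+d\lambda$ with $\lambda$ invariant and*
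$$|\nabla^k\lambda|\le C_k\,r_p^{-1+\epsilon}\ell^{-\epsilon-k},$$
*where $\epsilon>0$ may be taken arbitrarily small.*

Take $\epsilon\le1/8$. On $Y_p=\mathbb C^3\times_{T'}T$ we obtain the closed Cayley form
$$\Phi^p=\tfrac12(\omega-\theta_3\wedge\theta_4)^2+\operatorname{Im}\big(\Omega\wedge(\theta_3-i\theta_4)\big).$$
The same expression with $\omega^{(1)}$ in place of $\omega$ expands to $\Psi^p$. Here one uses $N(H^p)=\operatorname{diag}(0,0,\sigma,\sigma)$, where $\sigma$ is the determinant of the upper $2\times2$ block of $H^p$.

Put $\beta_p=\lambda\wedge(\omega^{(1)}-\theta_3\wedge\theta_4+\frac12d\lambda)$. For a large fixed $r_0$ and $r_p\ge r_0/2$, we have
$$\Phi^p=\Psi^p+d\beta_p,\qquad|\nabla^k\beta_p|\le C_k\,r_p^{-7/8}\ell^{-k}.\tag{3}$$

## 3. The manifold and the weights

Dilate $\Gamma$ so that disjoint edges are at least $10$ apart, and so that each ball of radius $10$ about a vertex meets only its three edges and no other vertex. Then dilate again by a large factor $R$. From now on $\Gamma$ denotes this curve. **All constants are independent of $R$.**

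Let $H$ be given by (2), let $\theta$ be a connection with curvature $F(H)$, and put $\Psi=\Psi_H$. We extend the bundle over $\Gamma$ as follows.

*Vertices.* On $B(p,5R)$, write $H=H^p+H'$ and $F(H')=d\gamma$. By scaling, we can arrange
$$|\partial^kH'|+|\partial^k\gamma|\le C_kR^{-1-k}.\tag{4}$$
Identify the bundle with that of $Y_p$ so that $\theta=\theta^p+\gamma$, and glue in this part of $Y_p$.

*Edges.* Take a ball of radius $3$ centred on an edge $e$, at distance at least $r_0/2$ from the vertices. There $H=hP_e+S$ and $F(S)=d\gamma$, with $S$ and $\gamma$ uniformly bounded in every $C^k$. The bounds are $C_k/R$ if the centre is at least $R/2$ from the vertices. Identify the bundle with that of $X_{v_e}$ so that $\theta=\theta^0+\gamma$, and glue in this part of $X_{v_e}$.

On overlaps, two such identifications differ by a smooth map from the base to $T$ with uniformly bounded derivatives. We obtain a smooth $T$-manifold $M$ and a proper map $x:M\to\mathbb R^4$ identifying $M/T$ with $\mathbb R^4$. By Lemmas 1 and 2, $\Psi$ is smooth and closed away from the fibres over the vertices.

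Form an invariant metric $g_0$ by patching the metric of $\Phi^p$ on $\{r_p\le2r_0\}$, the edge metrics, and $dx^2+\theta^2$ on $\{\ell\ge2\}$. It is complete. Uniformly in $R$, its injectivity radius is bounded below, and its curvature, the $U_i$, and all their derivatives are bounded. The map $x$ is a quasi-isometry. Preimages of unit balls have bounded diameter and volume comparable to $1$.

**Notation.** We write $\alpha=O(f)$ if $|\nabla^k\alpha|\le C_kf$ for all $k$. On $\{\ell\ge2\}$ we identify an invariant form with its coefficients in the coframe $(dx,\theta)$. For coefficients, $\alpha=O_*(f)$ means $|\partial^k\alpha|\le C_kf\ell^{-k}$ for all $k$.

For non-parallel edges $e,f$, put
$$\ell_e=1+\operatorname{dist}(x,e),\qquad\rho_{ef}=R+\operatorname{dist}(x,e)+\operatorname{dist}(x,f).$$
Summing over ordered non-parallel pairs, put
$$w=\ell^{-7/8},\qquad q=\sum\rho_{ef}^{-3/4},\qquad G_j=\sum\ell_e^{-j}\rho_{ef}^{-7/8}\quad(j=1,2).$$
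These weights vary by bounded factors on unit balls, and $G_1\le wq$.

**Lemma 3.**

(i) $\sum_e\ell_e^{-1}\le Cw$.

(ii) *We have $q\le CR^{-3/4}$, and $q\to0$ at infinity. For $s>3$, $\int_{\mathbb R^4}\ell^{-s}q^2\le C_sR^{-1/4}$.*

(iii) $\int_{\mathbb R^4}|x-y|^{-3}G_j(y)\,dy\le C\ell(x)^{1-j}q(x)$ *for $j=1,2$.*

*Proof.* (i) Let $a$ be an edge nearest to $x$. At most five edges meet $a$. Any other edge $e$ has $\ell_e\ge\frac12\operatorname{dist}(e,a)$, so $\ell_e^{-1}\le Cw\operatorname{dist}(e,a)^{-1/8}$. Now sum over $e$.

(ii) Put $D_{ef}=R+\operatorname{dist}(e,f)$. Sparseness and scaling give $\sum_{e\ne f}D_{ef}^{-1/8}\le CR^{-1/8}$. Since $\rho_{ef}\ge D_{ef}$, the bound on $q$ follows.

The angles between non-parallel edges are bounded below, so $\{\rho_{ef}\le\tau\}$ has diameter at most $C\tau$. Dominated convergence now gives $q\to0$ at infinity.

Let $x_0$ minimise $\rho_{ef}$. On the set where $a$ is a nearest edge,
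$$\rho_{ef}\ge c\,(D_{ef}+D_{ea}+|x-x_0|).$$
Integrate $\ell^{-s}\rho_{ef}^{-3/2}$ over this set, first perpendicular to the line containing $a$ and then along it. The result is at most
$$C(D_{ef}+D_{ea})^{-1/2}\le CD_{ef}^{-1/4}D_{ea}^{-1/4}.$$
Summing over $a$ gives $\|\ell^{-s/2}\rho_{ef}^{-3/4}\|_{L^2}\le CD_{ef}^{-1/8}$. Now sum over the pairs.

(iii) Fix a pair and write $\rho=\rho_{ef}$, so that $\rho\ge\ell_e$. For $0\le s<3$ and any ball $B_\tau$ of radius $\tau$,
$$\int_{B_\tau}\ell_e^{-s}\le C\tau^{4-s}.\tag{5}$$
Splitting at $|x-y|=\ell_e(x)/2$ and summing dyadically gives
$$\int|x-y|^{-3}\ell_e(y)^{-s}\,dy\le C\ell_e(x)^{1-s}\qquad(1<s<3).$$

If $|x-y|\le\rho(x)/4$, then $(\ell_e^{-j}\rho^{-7/8})(y)\le C\rho(x)^{-3/4}\ell_e(y)^{-j-1/8}$. So this region contributes at most $C\ell_e(x)^{1-j}\rho(x)^{-3/4}$.

For $\tau\ge\rho(x)/4$, the shell $\tau\le|x-y|\le2\tau$ lies in $\{\rho\le8\tau\}$. Decomposing this set dyadically in $\rho$ and using (5) gives $\int_{\rho\le8\tau}\ell_e^{-j}\rho^{-7/8}\le C\tau^{25/8-j}$. The dyadic shells therefore contribute at most $C\rho(x)^{1/8-j}\le C\ell_e(x)^{1-j}\rho(x)^{-3/4}$ in total. Sum over the pairs. ∎

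## 4. The approximate solution

Fix a smooth function $\chi$ equal to $1$ near $(-\infty,1]$ and to $0$ near $[2,\infty)$.

By (4) and Lemma 2, $\Psi-\Psi^p=O(1/R)$ on $\{r_0\le r_p\le R\}$. The shell $\{r_0\le r_p\le2r_0\}\subset Y_p$ is independent of $R$. It is homotopy equivalent to $(\mathbb C^3\setminus0)\times T^2$, so its fourth cohomology vanishes. On the shell we can therefore write $\Psi-\Psi^p=d\alpha_p$, with $\alpha_p=O(1/R)$ invariant.

Define
$$\widetilde\Psi=\begin{cases}\Phi^p+d\big((1-\chi(r_p/r_0))\alpha_p\big)&r_p\le2r_0,\\ \Psi+d\big(\chi(r_p/R)\beta_p\big)&2r_0\le r_p\le2R,\\ \Psi&\text{elsewhere.}\end{cases}$$
By (3), this is a smooth closed invariant form on $M$.

The Cayley forms make up a submanifold $\mathcal C\subset\bigwedge^4\mathbb R^8$. Its tangent space at $\Phi_I$ contains all anti-self-dual forms, and its normal space is $\bigwedge^4_{27}$ [J, §10.5]. Let $\pi_{27}$ be the projection onto the normal space.

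Writing $\mathcal C$ as a graph over its tangent space gives a smooth map $\mathcal N$ from a neighbourhood of $\Phi_I$ to $\bigwedge^4_{27}$ with
$$\mathcal N|_{\mathcal C}=0,\qquad y-\mathcal N(y)\in\mathcal C,\qquad D\mathcal N(\Phi_I)=\pi_{27}.$$
We shall use the identity
$$\mathcal N(y+z)=\mathcal N(y)+\pi_{27}z+\int_0^1\big(D\mathcal N(y+sz)-D\mathcal N(\Phi_I)\big)z\,ds.\tag{6}$$

For $\ell\ge2r_0+2$, both $\widetilde\Psi$ and $\Phi_{I+H}$ equal $\Phi_I+O(w)$. Fix $K\ge2r_0+2$ so large that, for $\ell\ge K$, these forms and the $\Phi^p$ have coefficients well inside the domain of $\mathcal N$. Let $\kappa=O(1)$ be a cutoff on $\mathbb R^4$ equal to $0$ for $\ell\le K$ and to $1$ for $\ell\ge2K$.

Call a locally defined Cayley form *controlled* if it is $O(1)$ and its metric is uniformly equivalent to $g_0$.

**Lemma 4.** *For large $R$ the following hold.*

(i) *On $\{\ell\le3K\}$, the form $\widetilde\Psi$ locally differs by $O(q)$ from a controlled Cayley form.*

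(ii) *There is a smooth map $E:\mathbb R^4\to\bigwedge^4\mathbb R^8$, with $|E|\le CG_1$ and $|\partial^kE|\le C_kG_2$ for $k\ge1$, such that*
$$\mathcal N(\widetilde\Psi)=\pi_{27}E+O(w^2q)\qquad\text{on }\{\ell\ge2K\}.$$

*Proof.* On $\{r_p\le4R\}$, the pairs of edges at $p$ give
$$q\ge cR^{-3/4},\qquad G_j\ge cR^{-7/8}\ell^{-j}.\tag{7}$$
Call the set where all $r_p\ge R$ the *outer region*. There, non-parallel edges satisfy $\ell_e+\ell_f\ge c\rho_{ef}$, that is,
$$\ell_e^{-1}\ell_f^{-1}\le C(\ell_e^{-1}+\ell_f^{-1})\rho_{ef}^{-1}.\tag{8}$$

(i) For $r_p\le R$ we have $\widetilde\Psi=\Phi^p+O(1/R)$, which suffices by (7).

In the outer region, $\widetilde\Psi-\Psi=O(q)$ by (3) and (7). Let $e$ be the nearest edge, and let $H_\parallel$ be the part of the sum (2) coming from edges parallel to $e$. By (1), $\Psi_{H_\parallel}=\Phi_{I+H_\parallel}$ off the singular orbits. By Lemma 2 it extends smoothly across them, within $O(1/R)$ of the edge model. By continuity it is a controlled Cayley form. Lemma 2 and (8) then give
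$$\Psi-\Psi_{H_\parallel}=O\Big(\sum_{f\nparallel e}\ell_f^{-1}\Big)=O(q).$$

(ii) *The outer region.* Group the $h_e$ by direction. Then $\Psi_H-\Phi_{I+H}$ is a polynomial in finitely many variables. By (1), it vanishes when only one variable is nonzero. So every monomial involves two different directions.

The quadratic part is $\sum_{e\nparallel f}h_eh_fE_{ef}$, with constants $E_{ef}$ from a finite set. Let $E_0$ be this sum with each $h_e$ smoothly cut off near $e$ and left unchanged where $\ell_e\ge2$. By (8), in the outer region,
$$|E_0|\le CG_1,\qquad|\partial^kE_0|\le C_kG_2\quad(k\ge1).$$
By Lemma 3(i), the higher monomials are $O(w^2q)$ for $\ell\ge K$. Applying (6) with $y=\Phi_{I+H}$ gives
$$\mathcal N(\Psi)=\pi_{27}E_0+O(w^2q)\tag{9}$$
on the part of the outer region where $\ell\ge K$.

*Near a vertex.* We claim that
$$\mathcal N(\widetilde\Psi)=O_*(R^{-7/8}\ell^{-1})\qquad\text{on }\{r_p\le4R,\ \ell\ge K\}.\tag{10}$$

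For $R\le r_p\le4R$, the edges other than the nearest one contribute $O_*(1/R)$ in total to $\sum h_e$. Hence $E_0=O_*(R^{-1}\ell^{-1})$ there, and the same bound holds for $\Psi-\Phi_{I+H}$ where $\ell\ge K$. Together with (3) and (6), this proves (10) in this range.

For $r_p\le R$, let $y\in\mathcal C$ be the coefficients of $\Phi^p$ in the coframe $(dx,\theta^p)$. Then $y=\Phi_I+O_*(\ell^{-1})$. By (3) and (4), the coefficients of $\widetilde\Psi=\Psi+d\beta_p$ in the coframe $(dx,\theta)$ are
$$y+L_{H'}+O_*(R^{-1}\ell^{-1}).$$
Now $L_{H'}=O_*(1/R)$ is tangent to $\mathcal C$ at $\Phi_I$, so $\pi_{27}L_{H'}=0$. Thus (6) proves (10).

*Patching.* Put
$$E=E_0+\sum_p\chi\big(r_p/(2R)\big)\big(\kappa\,\mathcal N(\widetilde\Psi)-E_0\big).$$
On $\{r_p\le4R\}$ we have $E=O_*(R^{-7/8}\ell^{-1})$, which gives the required bounds by (7). Elsewhere $E=E_0$. The identity in (ii) is exact where some $r_p\le2R$, and follows from (9) elsewhere. ∎

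**Proposition 5.** *For large $R$ there are an invariant closed 4-form $\Psi'$ and an invariant controlled Cayley form $\Theta$ on $M$ such that*
$$\Psi'-\widetilde\Psi=O(wq),\qquad\Psi'-\Theta=O(w^2q).$$
*In particular, $\|\Psi'-\Theta\|_{W^{7,2}}\le CR^{-1/8}$.*

*Proof.* Regard $E$ as a form on flat $\mathbb R^8$ depending only on $x$. Let $d_0$ be the flat exterior derivative and $E^+$ the self-dual part of $E$. Every self-dual 4-form $s$ satisfies $(d_0d_0^*s)^+=\frac12\Delta s$.

Put $b=2d_0^*\Delta^{-1}E^+$. Here $d_0^*\Delta^{-1}$ means convolution with the appropriate first derivatives of the Green's function of $\mathbb R^4$. By Lemma 3(iii), the integrals converge and
$$|b|\le Cq,\qquad|\partial^kb|\le C_kwq\quad(k\ge1).$$
The identity $(d_0b)^+=E^+$ holds for compactly supported $E$. It holds for our $E$ by truncation and dominated convergence. Hence $\pi_{27}d_0b=\pi_{27}E$.

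View $\kappa b$ as a 3-form on $M$ through the coframe $(dx,\theta)$, and put $\Psi'=\widetilde\Psi-d(\kappa b)$. On $\{\ell\ge2K\}$ we have $d\theta=O(w^2)$, so $db=d_0b+O(w^2q)$. By (6) and Lemma 4(ii),
$$\mathcal N(\Psi')=\mathcal N(\widetilde\Psi)-\pi_{27}d_0b+O(w^2q)=O(w^2q).$$
On $\{\ell\le3K\}$, the weight $w$ is comparable to $1$ and $d(\kappa b)=O(q)$, so Lemma 4(i) applies.

Thus $\Psi'$ everywhere differs locally by $O(w^2q)$ from a controlled Cayley form $\Theta_{\rm loc}$. For large $R$, the fibrewise $g_0$-nearest-point projection $\operatorname{pr}$ onto Cayley forms is defined and smooth at $\Psi'$, with uniform bounds. Put $\Theta=\operatorname{pr}\Psi'$. Then
$$\Theta-\Theta_{\rm loc}=\operatorname{pr}\Psi'-\operatorname{pr}\Theta_{\rm loc}=O(w^2q).$$
The Sobolev bound is Lemma 3(ii) with $s=7/2$. ∎

## 5. The exact solution

We use Joyce's device of solving for an anti-self-dual 4-form [J, Chapter 13]. In the form below it needs only bounded geometry. All operators refer to the metric of $\Theta$.

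Let $\Pi$ be the $L^2$-orthogonal projection onto the closure of $d^*C_c^\infty(\bigwedge^5)$. Put $\mathcal A\alpha=\Pi\alpha-*\Pi\alpha$, which is anti-self-dual. Both $\alpha-\Pi\alpha$ and $*\Pi\alpha$ are weakly closed. Therefore
$$d\mathcal A\alpha=d\alpha,\qquad d^*\mathcal A\alpha=\pm*d\alpha,\qquad\|\mathcal A\alpha\|_{L^2}\le2\|\alpha\|_{L^2}.$$
Summing the local elliptic estimates for $d+d^*$ shows that $\mathcal A$ is bounded on $W^{7,2}$, uniformly in $R$.

The infinitesimal action on $\Theta$ identifies trace-free symmetric endomorphisms $\xi$ with anti-self-dual forms $\eta$. For small $\eta$, the form
$$\Phi=(I+\xi)^*\Theta=\Theta+\eta+Q(\eta)$$
is a Cayley form. Here $Q$ is a polynomial with terms of degrees $2$, $3$ and $4$ and with $O(1)$ coefficients.

By bounded geometry, $W^{7,2}$ is a Banach algebra and embeds in $C^{2,1/2}$, with uniform constants. So on its unit ball,
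$$\|Q(\eta)-Q(\eta')\|\le C(\|\eta\|+\|\eta'\|)\,\|\eta-\eta'\|.$$
For large $R$, the map
$$\eta\longmapsto\mathcal A\big(\Psi'-\Theta-Q(\eta)\big)$$
is therefore a contraction of a ball of radius $CR^{-1/8}$ in the invariant anti-self-dual $W^{7,2}$ forms. Its fixed point satisfies $d\eta=-d\Theta-dQ(\eta)$, which says that $d\Phi=0$.

Applying $d^*$ and taking anti-self-dual parts gives
$$\tfrac12\Delta\eta+(d^*dQ(\eta))^-=-(d^*d\Theta)^-.$$
This system is strongly elliptic because $\eta$ is uniformly small. Schauder estimates show that $\eta$ is smooth.

Thus $\Phi$ is a smooth invariant closed Cayley form. Its metric is uniformly equivalent to $g_0$ and bounded in $C^2$. This proves completeness and (b).

## 6. Topology, graph and holonomy

### Proof of (c)

The singular orbits form a locally finite union of submanifolds of codimension four. Removing them changes neither $\pi_1$ nor $\pi_2$. The homotopy sequence of the remaining bundle is
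$$0\to\pi_2(M)\to H_2(\mathbb R^4\setminus\Gamma)\to\Lambda\to\pi_1(M)\to0,$$
and a sphere linking $e$ maps to $\pm v_e$.

By Alexander duality, $H_2(\mathbb R^4\setminus\Gamma)\cong H^1_c(\Gamma)$. Balancing excludes compact components of $\Gamma$, so this group has rank $\#\text{edges}-\#\text{vertices}$. This proves (c).

### Proof of (a)

Contracting a closed invariant form with fields $U_v$ gives a closed invariant form. In particular $\Phi(U_1,U_2,U_3,U_4)$ is constant, and it vanishes on a singular orbit. So the closed 1-forms $\Phi(U_j,U_k,U_l,\cdot)$ vanish along all orbits. Since $\pi_1(T)\to\pi_1(M)$ is onto, they have invariant primitives $\nu_i$. Thus $M$ is toric.

The corresponding contractions of $\Psi$ are the $dx_i$. To compare $\nu$ with $x$, let $m(y)$ be the supremum of $|\Phi-\Psi|$ over $x^{-1}(B(y,2))$. Set $m(y)=1$ instead when $y$ is within $2r_0+2$ of a vertex.

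Outside the sets $\{r_p\le2r_0\}$, the difference $\Phi-\Psi$ is a sum of three kinds of terms:

- a term bounded in $W^{7,2}$;
- a term $O(wq)$;
- terms $O(r_p^{-7/8}\ell^{-1})$ supported in $\{r_p\le2R\}$.

We have $(wq)^{7/2}\le C\ell^{-49/16}q^2$. Local Sobolev embedding, Lemma 3(ii) and direct integration, respectively, show that $m$ is bounded in $L^{7/2}\cap L^\infty$ uniformly in $R$, and tends to zero at infinity.

The function $f=\nu-x$ on $\mathbb R^4$ has oscillation at most $Cm(y)$ on $B(y,1)$. Its mollification $\bar f$ at unit scale satisfies $|f-\bar f|+|\nabla\bar f|\le Cm$. By the Sobolev inequality on $\mathbb R^4$, after adding a constant to $\nu$, we have $\|\bar f\|_{L^{28}}\le C$. Since $\bar f$ is uniformly Lipschitz, it follows that
$$|\nu-x|\le C,\qquad\nu-x\to0\ \text{ at infinity}.\tag{11}$$

So $\nu:M/T\to\mathbb R^4$ is proper. It is a local homeomorphism by [MS2, Theorem 4.1], hence a covering, hence a homeomorphism.

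Over an edge $e$ we have $U_{v_e}=0$, so $d\nu$ takes values in $\mathbb Rv_e$. Thus $\nu$ maps $e$ injectively into a line parallel to $e$. By (11), the vertices move by at most $C$, and unbounded edges stay on their lines. Multiplying $\Phi$ by a positive constant multiplies $\nu$ by that constant. Undoing the dilations in this way reduces the displacement to at most $C/R<\delta$.

Suppose $\Gamma$ has no cycles. Each component with vertices then has a vertex on at least two unbounded edges. That vertex cannot move, so the line of its third edge is also fixed. Induction on the number of vertices gives $\Gamma'=\Gamma$.

### Parallel forms

Every parallel form $\alpha$ is $T$-invariant. Indeed, $\beta=\mathcal L_U\alpha=d(\iota_U\alpha)$ is parallel and has a bounded primitive. Integrating by parts against $\chi(|x|/r)\beta$ gives $|\beta|^2r^4\le C_\alpha r^3$ for large $r$. So $\beta=0$.

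Now assume $\operatorname{rank}\Lambda_\Gamma\ge3$, and let $X$ be a parallel vector field. The functions $g(X,U_a)$ and $\Phi(X,U_a,U_b,U_c)$ are constant. They vanish when $a$ is an edge direction, because then $U_a$ has a zero. The corresponding products $a\wedge b\wedge c$ span $\bigwedge^3\mathbb R^4$, so $d\nu(X)=0$.

On the free orbits, $d\nu$ has rank four [MS2, §3]. So $X$ is tangent to these orbits and orthogonal to $U_a$ for every $a\in\Lambda_\Gamma$. Hence
$$\dim\{\text{parallel vector fields}\}\le4-\operatorname{rank}\Lambda_\Gamma.\tag{12}$$

### Proof of (d)

Here $M$ is simply connected and Ricci-flat, and by (12) it has no nonzero parallel vector field. By the theorems of de Rham and Berger, its holonomy is SU(2)×SU(2), Sp(2), SU(4) or Spin(7).

In the first three cases, $M$ has a parallel Kähler form and a parallel complex volume form. Both are $T$-invariant. The value of the Kähler form on $(U_a,U_b)$ is constant and vanishes when $a$ is an edge direction. So the free orbits are Lagrangian.

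The complex volume form is then nonzero on $(U_1,U_2,U_3,U_4)$ along free orbits. But this value is constant and vanishes on singular orbits, a contradiction. The holonomy is therefore Spin(7).

### Proof of (e)

Rotate so that $u=|u|e_4$. The fourth row of $H$ vanishes, and $\theta_4$ is a smooth closed 1-form on $M$. Put $\sigma=U_4^\flat-\theta_4$.

For the metrics of $\Phi_{I+H}$ and $\Phi_{I+H_\parallel}$, we have $U_4^\flat=\theta_4$. Outside a compact set, $\Phi$ differs from the first form where $\ell\ge K$, and from the second where $\ell\le3K$, by $O(wq)$ plus a $W^{7,2}$ term. Hence $\sigma\in L^{7/2}\cap L^\infty\subset L^4$.

Since $U_4$ is Killing and $M$ is Ricci-flat, $d^*d\sigma=d^*dU_4^\flat=0$. With $\chi_r=\chi(|x|/r)$, integration by parts gives
$$\|\chi_r\,d\sigma\|_{L^2}\le2\|d\chi_r\|_{L^4}\,\|\sigma\|_{L^4(|x|\ge r)}.$$
The right side tends to zero, because quartic volume growth bounds $\|d\chi_r\|_{L^4}$. So $dU_4^\flat=0$, and $U_4$ is parallel. Its length is $1$, as one sees at infinity.

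The form $U_4^\flat$ has period $2\pi|u|$ on the generator $u$ of $\pi_1(M)\cong\mathbb Z$. It therefore integrates to a map $M\to\mathbb R/2\pi|u|\mathbb Z$ that is equivariant for the circle generated by $u$. This splits $M$ isometrically as $S^1\times M'$, with $M'$ simply connected.

The 3-form $\iota_{U_4}\Phi$ is a torsion-free G₂-structure on $M'$. The 3-torus generated by $\Lambda_\Gamma$ is tangent to $M'$ and preserves this structure, and $\nu$ supplies its multi-moment maps. By (12), $M'$ has no nonzero parallel vector field. Its holonomy is therefore G₂ [J, §10.2]. This completes the proof of the Theorem. ∎
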